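# Shintani relation for symplectic and odd orthogonal groups: Arthur packets

Claude

*Autonomous unpublished manuscript*

**Contents.** 1. Introduction. 2. Notation and basic facts (local). 3. Results (local). 4. Notation and basic facts (global). 5. Results (global). 6. Proofs. 7. Appendix: involutions and triangular matrices. 8. Bibliography.

**Abstract.** Let $G$ be a split symplectic or odd special orthogonal group, and $E/F$ a cyclic extension of $p$-adic fields of prime degree. We prove the base change character identity for every Arthur parameter $\psi$ of $G(F)$. Composed with the norm, the stable character of $\psi$ is the signed sum of the twisted characters of the Galois-stable members of the packet of $\psi|_E$. There is no condition on $p$, on the rank, or on the ramification of $E/F$.

## 1. Introduction

The purpose of this paper is to establish local cyclic base change, as an identity of characters, for all Arthur packets of $Sp_{2n}$ and $SO_{2n+1}$.

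Fix a cyclic extension $E/F$ of $p$-adic fields, of prime degree $l$, and a generator $\sigma$ of its Galois group. Let $G$ be one of these two split groups. Arthur ([Ar2]) attaches to a parameter $\psi$ a packet $\mathcal P(\psi)$ of unitary representations of $G(F)$, and a stable character
$$\Theta_\psi=\sum_{\pi\in\mathcal P(\psi)}\langle s_\psi,\pi\rangle\,\chi_\pi ,\qquad \langle s_\psi,\pi\rangle=\pm1 .$$
Restriction to the Weil group of $E$ gives a parameter $\psi_E$. The theory of twisted endoscopy predicts that the two packets are linked through the norm map $\mathcal N$. This is not part of Arthur's construction, in which the base field never changes. We prove:

**Theorem.** *Each $\sigma$-stable $\Pi\in\mathcal P(\psi_E)$ has a unique extension $\Pi^\psi$ to $G(E)\rtimes Gal(E/F)$ such that, for all $\sigma$-regular $g\in G(E)$,*
$$\sum_{\Pi\in\mathcal P(\psi_E),\ \Pi\simeq\Pi^\sigma}\langle s_{\psi_E},\Pi\rangle\ \chi_{\Pi^\psi}(g\sigma)=\Theta_\psi(\mathcal Ng).\tag{1.1}$$

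For general linear groups, the corresponding relation is due to Shintani and Langlands for $GL_2$ ([Lan]), to Arthur and Clozel for tempered representations ([AC]), and to Badulescu and Henniart for unitary representations ([BH]). For real groups, Clozel treated tempered packets ([Cl1]) and Johnson certain cohomological ones ([Jo]). For general groups, Labesse obtained weak global base change in the presence of Steinberg components ([Lab]). Base change of tame supercuspidal data is studied by Cotner and Feng ([CF]). The tempered case of (1.1) is among the identities conjectured in [Ka]. We know of no published proof for our groups in arbitrary rank, even in that case.

We use the classification of [Ar2]. The results left unproved there are reduced in [AGIKMS] to the twisted weighted fundamental lemma. Our theorems inherit this dependence and add no other. We do not treat composite degrees, even orthogonal groups, or the extension $\mathbb C/\mathbb R$.

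All proofs are in Section 6. They rest on a global trace identity (**Theorem D**), obtained with a stabilizing test function as in [Cl4] and [Lab]. A general $\psi$ has no globalization with a Steinberg or a cohomological component. So, borrowing an idea from [Ar2], Chapter 7, we place the stabilizing function where the parameter is Aubert dual to a discrete one. For odd $l$ this leads directly to (1.1).

For $l=2$, many global parameters have the same base change, and the trace formula does not separate them. We double the place under study, which bounds the mean square of the unknown coefficients by $1$. A congruence, deduced from the Shintani relation for unitary representations of $GL_N$, shows that these coefficients are odd integers. Hence they all equal $\pm1$.

## 2. Notation and basic facts (local)

### 2.1. Groups and parameters

The dual group $\hat G$ is $SO_N(\mathbb C)$ with $N=2n+1$, or $Sp_N(\mathbb C)$ with $N=2n$. Put $H=Sp_{2n}$ in the first case and $H=GSpin_{2n+1}$ in the second. The derived group $H'$ is simply connected. The quotient $H/H'$ is trivial or $\mathbb G_m$, and $\nu:H\to H/H'$ is surjective on points over any field.

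We view representations of $G$ as representations of $H$, and take test functions on $H$. An element is **regular** if its image in $G$ is strongly regular semisimple.

Let $L_F=W_F\times SU(2)$. An **$L$-parameter** of $G$ is an $N$-dimensional semisimple representation $\phi$ of $L_F$ which factors through $\hat G$. Writing $\phi=\bigoplus\phi_j|\cdot|^{a_j}$ with $\phi_j$ bounded and $a_j$ real, put $\|\phi\|^2=\sum a_j^2\dim\phi_j$. Then $\|\phi_E\|=\|\phi\|$.

A representation of $L_F$ is **discrete** if it is a sum of distinct irreducible self-dual representations of the same type, orthogonal or symplectic.

Let $S_b$ be the irreducible representation of $SL_2(\mathbb C)$ of dimension $b$. An **Arthur parameter** is a representation $\psi=\bigoplus\phi_i\otimes S_{b_i}$ which factors through $\hat G$, with the $\phi_i$ bounded. It has **good parity** if all its irreducible summands are self-dual of the type of $\hat G$. We write:

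- $\phi_\psi$ for the associated $L$-parameter;
- $\pi_\psi$ for the unitary representation of $GL_N(F)$ with parameter $\phi_\psi$;
- $\mathcal S_\psi$ for the component group of the centralizer of $\psi$ modulo $Z(\hat G)$;
- $s_\psi$ for the image of $-1\in SL_2(\mathbb C)$.

### 2.2. Packets

We fix a Whittaker datum over $F$. Composition with the trace gives a $\sigma$-invariant one over $E$.

For an $L$-parameter $\phi$, let $\Lambda_\phi$ be the sum of the characters of the standard modules attached to $\phi$. It is stable. Each member of the $L$-packet of $\phi$ occurs once in $\Lambda_\phi$, and the other constituents have parameters of smaller norm ([BW], XI.2.13).

The **base member** $\pi^0_\phi$ is the Langlands quotient whose tempered datum corresponds to the trivial character of the component group. That datum is generic ([Ar2], Proposition 8.3.2). We put $\pi^0_\psi=\pi^0_{\phi_\psi}$, and write $\Pi^0$ instead of $\pi^0$ over $E$.

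We use the following facts.

**(P1)** The packet $\mathcal P(\psi)$ is a finite set, without multiplicities, of irreducible unitary representations. Each member carries a character $\langle\cdot,\pi\rangle$ of $\mathcal S_\psi$. For a non-central semisimple $s$ centralizing $\psi$, the sum $\sum_\pi\langle ss_\psi,\pi\rangle\chi_\pi$ is a transfer from a proper endoscopic group. If $\psi$ is unramified, exactly one member is spherical, and it lies in the $L$-packet of $\phi_\psi$. See [Ar2], Theorem 2.2.1, [Mo], [Xu], and [Ta], Lemma 4.1.1. Packets over $\mathbb C$ are also multiplicity free ([MR]).

**(P2)** Suppose $\psi=\psi_1\oplus\psi_0\oplus\psi_1^\vee$. Then $\mathcal P(\psi)$ is the disjoint union, over $\pi_0\in\mathcal P(\psi_0)$, of the sets of constituents of the multiplicity free representations $\pi_{\psi_1}\rtimes\pi_0$. For such a constituent $\pi$ we have $\langle s_\psi,\pi\rangle=\langle s_{\psi_0},\pi_0\rangle$. See [Ar2], Proposition 2.4.3 and its proof.

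**(P3)** Let $\theta$ be the pinned outer involution of $GL_N$. Expand the $\theta$-twisted character of $\pi_\psi$ in twisted standard characters, with Whittaker normalizations, and call the coefficients $n(\psi,\phi)\in\mathbb Z$. Then
$$\Theta_\psi=\sum_\phi n(\psi,\phi)\Lambda_\phi,$$
the sum being over $L$-parameters of $G$. We have $n(\psi,\phi_\psi)=1$, and the other terms have $\|\phi\|<\|\phi_\psi\|$. See [Ar2], (2.2.9), (2.2.12) and the proof of Proposition 7.4.1. This also holds over $\mathbb C$.

In particular the $L$-packet of $\phi_\psi$ lies in $\mathcal P(\psi)$, and $\langle s_\psi,\pi\rangle=1$ on it.

**(P4)** Suppose $\psi$ is trivial on $SU(2)$. Then $\mathcal P(\psi)$ consists of the Aubert duals of the members of the tempered packet obtained by exchanging the roles of $SU(2)$ and $SL_2(\mathbb C)$. See [Ar2], Section 7.1, [Xu] and [AGIKMS].

### 2.3. Twisted characters

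Put $\tilde G=G(E)\rtimes\langle\sigma\rangle$. For each $\sigma$-stable irreducible $\Pi$, fix an extension to $\tilde G$. Let $I_\Pi$ be the action of $\sigma$, and put $\chi_{\Pi,\sigma}(h)=\mathrm{tr}(\Pi(h)I_\Pi)$. These distributions are locally integrable functions ([Cl3]), so they are linearly independent on the $\sigma$-regular set.

For a base member $\Pi^0_{\phi_E}$ we always choose the **normalized operator**, defined as for $GL_N$ in [AC] and [BH]. One takes the operator on the generic tempered datum which fixes a Whittaker functional, induces it, and passes to the Langlands quotient.

Let $V$ be a representation of $\tilde G$ of finite length. An irreducible subquotient either extends a $\sigma$-stable $\Pi$, or is induced from $G(E)$ and has twisted character zero. So
$$\chi_{V,\sigma}=\sum_\Pi c_V(\Pi)\,\chi_{\Pi,\sigma},\tag{2.1}$$
where $c_V(\Pi)$ is a sum of $[V:\Pi]$ roots of unity of order dividing $l$.

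### 2.4. Norms and matching functions

For $\delta\in H(E)$, the element $\delta\delta^\sigma\cdots\delta^{\sigma^{l-1}}$ determines a stable class $\mathcal N\delta$ in $H(F)$ ([Ko]). We call $\delta$ **$\sigma$-regular** if $\mathcal N\delta$ is regular.

Functions $h$ on $H(E)$ and $f$ on $H(F)$ **match** if the stable orbital integral of $f$ at a regular $\gamma$ equals the stable twisted orbital integral of $h$ at $\delta$ when $\gamma\in\mathcal N\delta$, and vanishes when $\gamma$ is not a norm. Every $h$ has a matching $f$ ([Lab], Chapter 3). If $E/F$ is unramified, a spherical $h$ matches its image $b(h)$ under the base change homomorphism ([Cl4]).

For a stable character $\Theta$ and $h$ with $\sigma$-regular support, the Weyl integration formula gives
$$\Theta(f)=(\Theta\circ\mathcal N)(h).$$
Constant terms of matching functions match. Hence relations of the form $\chi_{V,\sigma}=\Theta\circ\mathcal N$ are preserved by parabolic induction.

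At a split place, $h=h_1\otimes\dots\otimes h_l$ is always matched with $f=h_1*\dots*h_l$. We let $\sigma$ act on $\pi^{\otimes l}$ by cyclic permutation, and the twisted trace of $h$ is then $\mathrm{tr}\,\pi(f)$.

We call $f$ **elliptic** if it is supported on the regular elliptic set. We call it **stabilizing** if, in addition, its orbital integrals are constant on stable classes. The transfers of a stabilizing $f$ to proper endoscopic groups vanish. So (P1) gives
$$\sum_{\pi\in\mathcal P(\psi)}\langle ss_\psi,\pi\rangle\,\mathrm{tr}\,\pi(f)=0\quad\text{for non-central }s.\tag{2.2}$$

## 3. Results (local)

The first statement is known: see [AC], Chapter 1, Theorem 6.2, and [BH], Theorem D. The parameter of the base change is the restricted parameter ([HT]).

**Theorem A.** *Let $\pi$ be an irreducible representation of $GL_m(F)$ which is essentially tempered or unitary. Its base change $\pi_E$, with the normalized operator, satisfies $\chi_{\pi_E,\sigma}=\chi_\pi\circ\mathcal N$.*

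Our local results are the next two theorems.

**Theorem B.** *For every $L$-parameter $\phi$ of $G$ over $F$, there is a representation $V_\phi$ of $\tilde G$ of finite length such that:*

*(a) the character of its restriction to $G(E)$ is $\Lambda_{\phi_E}$;*

*(b) its twisted character is $\Lambda_\phi\circ\mathcal N$;*

*(c) $c_{V_\phi}(\Pi^0_{\phi_E})=1$.*

**Theorem C.** *Let $\psi$ be an Arthur parameter of $G$ over $F$.*

*(a) There are unique $l$-th roots of unity $\zeta_\psi(\Pi)$ such that*
$$\Theta_\psi\circ\mathcal N=\sum_{\Pi\in\mathcal P(\psi_E),\ \Pi\simeq\Pi^\sigma}\langle s_{\psi_E},\Pi\rangle\,\zeta_\psi(\Pi)\,\chi_{\Pi,\sigma}.$$

*(b) For the base member, $\zeta_\psi(\Pi^0_{\psi_E})=1$.*

Letting $\sigma$ act on $\Pi$ by $\zeta_\psi(\Pi)I_\Pi$ gives the Theorem of the Introduction.

**Example.** The extensions depend on $\psi$, and not only on $\psi_E$. Take $G=SL_2$ and $l=2$. Let $\eta$ be the character of $E/F$, and $\chi\ne1,\eta$ a quadratic character. The parameters $\eta\oplus\chi\oplus\chi\eta$ and $1\oplus\chi\oplus\chi$ have the same restriction to $E$. The first stable character is non-zero on elliptic elements near $1$, which are norms. The second is induced, so it vanishes there.

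## 4. Notation and basic facts (global)

Let $\mathbf E/\mathbf F$ be a cyclic extension of degree $l$ of **totally complex** number fields, with Galois group generated by $\sigma$. Let $X$ be the corresponding group of $l$ Hecke characters. When $l=2$, let $\eta$ be its non-trivial element.

A **global parameter** is a formal sum $\Psi=\boxplus_{i=1}^r\mu_i\boxtimes S_{b_i}$ of distinct terms, of total dimension $N$ and trivial determinant. Here $\mu_i$ is a self-dual cuspidal representation of $GL_{N_i}$, and each term has the type of $\hat G$. The group $\mathcal S=\mathcal S_\Psi$ is $\{\pm1\}^r/\{\pm1\}$.

By [Ar2], Theorem 1.5.2, the discrete spectrum of $G$ is a direct sum of spaces $L^2_\Psi$, characterized by their Satake parameters. When the $\mu_i$ are tempered everywhere, $L^2_\Psi$ is the multiplicity free sum of those $\pi=\otimes\pi_x$, with $\pi_x\in\mathcal P(\Psi_x)$, which satisfy
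$$\prod_x\langle\cdot,\pi_x\rangle=\varepsilon_\Psi\quad\text{on }\mathcal S.\tag{4.1}$$
The values of $\varepsilon_\Psi$ are products of root numbers $\varepsilon(\frac12,\mu_i\times\mu_j)$, with $\mu_i$ and $\mu_j$ of opposite types.

We call $\Psi$ **persistent** if the $\mu_i$ are tempered everywhere, and their base changes to $\mathbf E$ are cuspidal, pairwise non-isomorphic, and of the same types as the $\mu_i$. These base changes then form a global parameter $\Psi_{\mathbf E}$ with the same group $\mathcal S$.

For a persistent $\Psi$ we define a set $\mathcal A$ of parameters with base change $\Psi_{\mathbf E}$.

- If $l$ is odd, $\mathcal A=\{\Psi\}$.
- If $l=2$, $\mathcal A$ consists of the $\boxplus\,\eta^{e_i}\mu_i\boxtimes S_{b_i}$ with $e_i\in\{0,1\}$. We require $\sum e_iN_ib_i$ to be even if $G=Sp_{2n}$, and $e_1=0$ if $G=SO_{2n+1}$. In both cases $|\mathcal A|=|\mathcal S|$.

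## 5. Results (global)

**Theorem D.** *Let $\Psi$ be persistent. Let $h=\otimes h_x$ and $f=\otimes f_x$ match at every place. Suppose that $u\neq u'$ are finite places, split in $\mathbf E$, with $f_u$ stabilizing and $f_{u'}$ elliptic. Then*
$$\mathrm{tr}\big(R(h)\sigma\mid L^2_{\Psi_{\mathbf E}}\big)=\frac1{|\mathcal S|}\sum_{\Psi'\in\mathcal A}\varepsilon_{\Psi'}(s_{\Psi'})\prod_x\Theta_{\Psi'_x}(f_x).$$

Here $R$ is the right regular representation, and the Archimedean test functions are $K$-finite.

## 6. Proofs

### 6.1. Comparison of the elliptic terms

Take $h$ and $f$ as in Theorem D, and integrate them over the split component of the centre. They are cuspidal at two places, so the simple form of the trace formula applies ([Ar1], Theorem 7.1; see also [MW] for the twisted case). Its spectral side is the discrete part. Its geometric side is a sum over regular elliptic classes, twisted for $h$, of volumes times orbital integrals.

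The next lemma follows the method of [Cl4] and [Lab].

**Lemma 6.1.** *The twisted geometric side for $h$ is $\kappa$ times the geometric side for $f$, where $\kappa>0$ does not depend on the functions.*

**Proof.** Fix a regular $\gamma\in H(\mathbf F)$, elliptic at $u$, with centralizer $T$. We compare the contributions of its stable class. Both vanish unless $\gamma$ is a norm at every place, so assume this.

By the Hasse norm theorem, $\nu(\gamma)$ is the norm of some $d\in(H/H')(\mathbf E)$. Let $Y\subset \mathrm{Res}_{\mathbf E/\mathbf F}H$ be the variety of those $\delta$ with $\nu(\delta)=d$ whose norm is geometrically conjugate to $\gamma$. Let $R_1\subset\mathrm{Res}_{\mathbf E/\mathbf F}H$ be the inverse image under $\nu$ of the diagonal copy of $H/H'$. By Hilbert's Theorem 90, the $\sigma$-classes with norm $\gamma$ correspond to the $R_1$-orbits of rational points of $Y$. This holds both globally and locally.

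The variety $Y$ is homogeneous under the simply connected group $\mathrm{Res}_{\mathbf E/\mathbf F}H'$, with stabilizer the torus $T'=T\cap H'$. Since $T'$ is anisotropic at $u$, we have $\ker^2(\mathbf F,T')=0$ ([PR], Proposition 6.12). So $Y$ satisfies the Hasse principle ([Bo], Section 7), and it has a rational point.

As $\mathbf F$ is totally complex, $H^1(\cdot,R_1)$ is trivial over $\mathbf F$ and over all its completions. The $\sigma$-classes with norm $\gamma$ are therefore parametrized by $H^1(\mathbf F,T)$, and locally by $H^1(\mathbf F_x,T)$.

Let $C$ be the torsion subgroup of the Galois coinvariants of $X_*(T)$. Tate–Nakayama duality gives an exact sequence
$$0\to\ker^1(\mathbf F,T)\to H^1(\mathbf F,T)\to\bigoplus_xH^1(\mathbf F_x,T)\to C.$$
Since $T$ is elliptic at $u$, the surjection from the coinvariants at $u$ to the global ones has finite kernel. So $H^1(\mathbf F_u,T)\to C$ is surjective.

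The twisted orbital integrals of $h_u$ are constant on $H^1(\mathbf F_u,T)$. Hence the sum of the global twisted orbital integrals above $\gamma$ is $|\ker^1(\mathbf F,T)|\,|C|^{-1}$ times the product of the local stable ones.

The same computation with $\mathbf E=\mathbf F$ applies to $f$. The volume factors on both sides are those of $T$, up to a constant, and the local stable integrals agree. ∎

### 6.2. Comparison of the spectral terms (Theorem D)

By Lemma 6.1, the two discrete parts are proportional. They are sums of traces, composed with unitary operators, on representations unitarily induced from the discrete spectra of Levi subgroups. These sums converge absolutely ([Mü]).

Vary $h$ in the spherical Hecke algebra outside a finite set of places. By linear independence of characters, we may keep only those terms whose Satake parameters, after base change to $\mathbf E$, are those of $\Psi_{\mathbf E}$.

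Let $\pi$ be a representation of $H(\mathbb A_{\mathbf F})$ which remains. Its Satake parameters in $GL_N(\mathbb C)$ are those of an isobaric representation, by [Ar2] for $Sp_{2n}$ and by [CFK] for $GSpin_{2n+1}$. By [JS] and [AC], the cuspidal constituents of that representation are
$$\xi_{i,a}\,\mu_i|\cdot|^a,\qquad 1\le i\le r,\quad a=\tfrac{b_i-1}2,\tfrac{b_i-3}2,\dots,\tfrac{1-b_i}2,$$
with uniquely determined $\xi_{i,a}\in X$.

Since $\pi$ is unitary, $\xi_{i,a}=\xi_{i,-a}$. If $H=GSpin_{2n+1}$, the Satake parameters have the central character $\omega$ of $\pi$ as their similitude factor. Thus
$$\omega=\xi_{i,a}\,\xi_{i,-a}=\xi_{i,a}^2.$$
So the twist of $\pi$ by some $\xi\circ\nu$, with $\xi\in X$, is a representation of $G$. On the twisted side, the remaining representations are already representations of $G$.

Proper Levi subgroups contribute to neither side. Indeed, the isobaric representation would then contain $\tau\boxplus\tau^\vee$ for a discrete representation $\tau$ of a general linear group. Some $\mu_{i,\mathbf E}|\cdot|^a$ would then occur twice, which persistence excludes.

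For $G=Sp_{2n}$, the remaining terms over $\mathbf F$ are therefore the traces on the $L^2_{\Psi'}$ with $\Psi'\in\mathcal A$. For $G=SO_{2n+1}$, they are the traces on the $l$ distinct twists of each of these spaces by the characters $\xi\circ\nu$. By (4.1),
$$\mathrm{tr}(R(f)\mid L^2_{\Psi'})=\frac1{|\mathcal S|}\sum_{s\in\mathcal S}\varepsilon_{\Psi'}(s)\prod_x\sum_{\pi_x}\langle s,\pi_x\rangle\,\mathrm{tr}\,\pi_x(f_x).$$
By (2.2) at $u$, only $s=s_{\Psi'}$ contributes. Multiplying $f$ by $\xi\circ\nu$ changes neither $f_u$ nor any stable orbital integral, so all the twists contribute equally.

This proves Theorem D up to a constant independent of $\Psi$ and of the functions. To compute it, take $\Psi=1\boxtimes S_N$ and functions with non-zero integrals. The two sides are then $\int h$ and $\int f$, which are equal by Section 2.4. So the constant is $1$. ∎

### 6.3. The auxiliary places

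**Lemma 6.2.** *Let $\psi=\bigoplus\rho_i\otimes S_{b_i}$ be a local parameter of good parity, where the $\rho_i$ are pairwise non-isomorphic irreducible representations of the Weil group.*

*(a) The characters of the members of $\mathcal P(\psi)$ are linearly independent on the regular elliptic set.*

*(b) The map $\pi\mapsto\langle\cdot,\pi\rangle$ is a bijection onto the dual of $\mathcal S_\psi$. There is a stabilizing $f$ such that $\mathrm{tr}\,\pi(f)=\langle s_\psi,\pi\rangle$ for every $\pi\in\mathcal P(\psi)$. In particular $\Theta_\psi(f)=|\mathcal S_\psi|$.*

**Proof.** By (P4), the packet consists of the Aubert duals of $|\mathcal S_\psi|$ distinct square integrable representations. Duality preserves characters on the elliptic set up to sign. So (a) follows from the orthogonality relations.

In particular the stable function $\Theta_\psi$ is non-zero at some regular elliptic element. Choose a stabilizing $f$, supported near the classes stably conjugate to it, with $\Theta_\psi(f)=|\mathcal S_\psi|$. By (2.2) and Fourier inversion, for each character $\rho$ of $\mathcal S_\psi$,
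$$\sum_{\langle\cdot,\pi\rangle=\rho}\mathrm{tr}\,\pi(f)=\rho(s_\psi).$$
So every $\rho$ occurs. By counting, each occurs exactly once. ∎

### 6.4. Globalization

**Lemma 6.3.** *Let $\psi=\bigoplus_{i=1}^r\phi_i\otimes S_{b_i}$ be a parameter of $G$ over $F$. Suppose each $\phi_i$ is discrete and each term has the type of $\hat G$. There exist $\mathbf E/\mathbf F$, finite places $v,u,u'$, and a persistent $\Psi=\boxplus\mu_i\boxtimes S_{b_i}$, such that:*

*(i) $\mathbf E_v/\mathbf F_v$ is $E/F$, and $\Psi_v=\psi$;*

*(ii) $u$ and $u'$ split in $\mathbf E$, and at each of them the $\mu_i$ are supercuspidal and pairwise non-isomorphic;*

*(iii) every finite place $x\ne v$ where $\Psi$ is ramified splits in $\mathbf E$.*

**Proof.** Put $N_i=\dim\phi_i$, and let $k$ be a $2$-adic field of large degree. We first choose pairwise non-isomorphic irreducible representations $\rho_i$ of $W_k$, with the dimension and type of $\phi_i$, such that $\prod(\det\rho_i)^{b_i}=1$.

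Let $K/k$ be unramified of degree $N_i$.

- If $N_i$ is even, let $K_0$ be the subfield of index two. Induce regular characters of $K^\times$ whose restriction to $K_0^\times$ is trivial, or is the character of $K/K_0$. This gives infinitely many choices of each type.
- If $N_i$ is odd, the additive group of the residue field is a Galois-equivariant quotient of $K^\times$. So $K^\times$ has a regular quadratic character, which induces an irreducible orthogonal representation. Twisting gives it any prescribed quadratic determinant.

We give distinct determinants to the odd-dimensional $\rho_i$. The condition on the product is empty for $SO_{2n+1}$. For $Sp_{2n}$ it can be met, because the number of odd $N_i$ is odd and $k$ has many quadratic characters.

Now take a totally real field $\mathbf F_0$ with places $v_0$ and $u_0$ whose completions are $F$ and $k$. We construct a self-dual cuspidal representation over $\mathbf F_0$ with components $\phi_i$ and $\rho_i$ at these places.

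By weak approximation, choose a global quadratic character with the required local determinants. For odd $N_i$, we twist by it to reduce to trivial determinant. In the even orthogonal case, we require it to be $\mathrm{sgn}^{N_i/2}$ at each real place. Then $\phi_i$ and $\rho_i$ are discrete parameters of a quasi-split symplectic or special orthogonal group $G_i$ over $\mathbf F_0$, which has discrete series at infinity.

If $G_i$ is a torus, any character of the compact group $G_i(F)\times G_i(k)$ extends to an automorphic character, and we take its transfer.

Otherwise we use [Cl2], Theorem 1B (see also [Sh]). It provides a cuspidal representation of $G_i$ with prescribed square integrable components at $v_0$, $u_0$ and infinity. Choose the infinitesimal character so that its entries differ pairwise by at least $2$. The global parameter is then trivial on $SL_2(\mathbb C)$. Its constituents are self-dual and, up to twist, regular algebraic, so they are tempered everywhere ([Ca]; [BLGGT], Theorem 2.1.1). The local parameters are thus $\phi_i$ and $\rho_i$. Since $\rho_i$ is irreducible, there is only one constituent.

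If $G=Sp_{2n}$, the total determinant is a quadratic character which is trivial at $v_0$ and $u_0$. Twisting one term of odd dimension by it makes the total determinant trivial.

Base change to a totally complex quadratic extension $\mathbf F$ in which $v_0$ and $u_0$ split. Let $v$ lie above $v_0$, and let $u,u'$ lie above $u_0$. The Grunwald–Wang theorem, which has no special case in prime degree, provides $\mathbf E$ satisfying (i)–(iii). The components at $u$ show that the base changes are cuspidal and distinct. They also show that the types are preserved ([Ar2], Theorem 1.4.2). ∎

### 6.5. Choice of test functions

Let $\Psi$ be persistent, with places $u,u'$ as in Lemma 6.3 (ii). Then $\mathcal S\simeq\mathcal S_{\Psi_u}$.

Let $S$ be a finite set containing $u$, $u'$, the infinite places, and the places where $\Psi$ or $\mathbf E/\mathbf F$ ramifies. Let $W$ be a set of non-split places in $S$. At each non-split $x\in S\setminus W$ we assume:

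$(*)$ For all $\Psi'\in\mathcal A$, the function $\Theta_{\Psi'_x}\circ\mathcal N$ is a finite combination of twisted characters, in which the base member of $\mathcal P(\Psi_{\mathbf E,x})$ has coefficient $1$.

We choose the test functions as follows.

- Outside $S$, take the units of the spherical Hecke algebras.
- At $u$, take the function of Lemma 6.2 (b).
- At the other places of $S\setminus W$, take $h_x$ with twisted trace $1$ on the base member. We require twisted trace $0$ on the finitely many other $\sigma$-stable representations occurring in the packet or in $(*)$. At non-split places we take $\sigma$-regular support. At $u'$ we take $f_{u'}$ elliptic, as Lemma 6.2 (a) allows.
- At $x\in W$, take any $h_x$ with $\sigma$-regular support.

The space $L^2_{\Psi_{\mathbf E}}$ is multiplicity free. So only its $\sigma$-stable summands $\Pi$ contribute to the twisted trace, and $\sigma$ acts on each by $z(\Pi)\bigotimes I_{\Pi_x}$ with $z(\Pi)^l=1$. Outside $S$ we use here the operator which fixes the spherical vector. Put $z(\Pi)=0$ if $\Pi$ does not satisfy (4.1).

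Theorem D becomes
$$\sum_{\Psi'\in\mathcal A}\varepsilon_{\Psi'}(s_{\Psi'})\prod_{x\in W}(\Theta_{\Psi'_x}\circ\mathcal N)(h_x)=\sum_{(\Pi_x)_{x\in W}}\ \sum_{\pi\in\mathcal P(\Psi_u)}z(\Pi)\,\langle s_\Psi,\pi\rangle\prod_{x\in W}\chi_{\Pi_x,\sigma}(h_x).\tag{6.1}$$
Here $\Pi_x$ runs over the $\sigma$-stable members of $\mathcal P(\Psi_{\mathbf E,x})$. The global representation $\Pi$ has these components on $W$ and $\pi^{\otimes l}$ at $u$. It is the base member elsewhere in $S$, and is spherical outside $S$.

### 6.6. Shintani relation for standard modules (Theorem B)

Write $\phi=\phi_1\oplus\ph<br>i_0\oplus\phi_1^\vee$, where $\phi_0$ is a discrete parameter of a group of the same series. Let $\delta_1,\dots,\delta_k$ be the essentially square integrable representations attached to the irreducible summands of $\phi_1$. We arrange that their exponents are non-negative and non-increasing.

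If Theorem B holds for $\phi_0$, put
$$V_\phi=\delta_{1,E}\times\dots\times\delta_{k,E}\rtimes V_{\phi_0}.$$
Claim (a) follows from (P2). Claim (b) follows from Theorem A and Section 2.4.

For (c), first induce to the Levi subgroup of the Langlands datum. The Jacquet integral is $\sigma$-invariant, so the induced operator fixes the Whittaker functional of the generic constituent. It therefore gives the normalized operator on the Langlands quotient. This is the argument used for $GL_N$ in [BH], Section 2.2.

In particular, Theorem B holds for parameters which factor through the maximal torus. It remains to treat a discrete $\phi$.

Apply Lemma 6.3 with $r=1$ and $b_1=1$. Choose a global Whittaker datum which gives the class of ours at $v$, and put its ramified places in $S$. Take $W=\{v\}$. The group $\mathcal S$ is trivial, and $\mathcal A$ and $\mathcal P(\Psi_u)$ are singletons. Condition $(*)$ holds by the case of the torus and Lemma 6.3 (iii). Thus (6.1) reads
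$$\Lambda_\phi\circ\mathcal N=\sum_{\Pi_v\in\mathcal P(\phi_E),\ \Pi_v\simeq\Pi_v^\sigma}z(\Pi)\,\chi_{\Pi_v,\sigma},\qquad z(\Pi)^l=1.$$

Let $V_\phi$ be the direct sum of the members of $\mathcal P(\phi_E)$. Let $\sigma$ act on a stable member by $z(\Pi)I_{\Pi_v}$, and permute the others in their orbits of length $l$. This proves (a) and (b).

When $\Pi_v$ is the base member, $\Pi$ is globally generic ([Ar2], Proposition 8.3.2). Its global Whittaker functional is $\sigma$-invariant and is a product of local ones. So $\sigma$ acts by the product of the normalized operators, and $z(\Pi)=1$. This proves (c). ∎

### 6.7. Integrality and a congruence

Let $\psi$ be any Arthur parameter. By (P3), Theorem B and (2.1),
$$\Theta_\psi\circ\mathcal N=\sum_\Pi t_\psi(\Pi)\chi_{\Pi,\sigma},\qquad t_\psi(\Pi)=\sum_\phi n(\psi,\phi)\,c_{V_\phi}(\Pi)\in\mathbb Z[e^{2\pi i/l}].\tag{6.2}$$
If $\|\phi\|<\|\phi_\psi\|$, then $\Pi^0_{\psi_E}$ does not occur in $V_\phi$. Hence
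$$t_\psi(\Pi^0_{\psi_E})=1.\tag{6.3}$$
So condition $(*)$ always holds, and Theorem C (b) will follow from Theorem C (a).

**Lemma 6.4.** *Suppose $l=2$ and $\psi$ has good parity. Then $t_\psi(\Pi)$ is odd for every $\sigma$-stable $\Pi\in\mathcal P(\psi_E)$.*

**Proof.** All congruences are modulo $2$. For an $N$-dimensional representation $\phi$ of $L_F$, let $m(\psi,\phi)$ be the coefficient of the standard character of $\phi$ in the ordinary character of $\pi_\psi$. Use the same notation over $E$. The Appendix, applied to $\theta$, gives
$$n(\psi,\phi)\equiv m(\psi,\phi)\quad\text{for self-dual }\phi,\tag{6.4}$$
and likewise over $E$.

Apply Theorem A to the unitary representation $\pi_\psi$, and, after parabolic induction, to the standard modules. The $\sigma$-twisted character of $\pi_{\psi_E}$ is then the sum over $\phi$ of $m(\psi,\phi)$ times the twisted standard character of $\phi_E$. The Appendix, applied to $\sigma$, gives
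$$\sum_{\phi_E=\phi'}m(\psi,\phi)\equiv m(\psi_E,\phi')\quad\text{for $\sigma$-stable }\phi'.\tag{6.5}$$

Suppose that $\phi'$ is a parameter of $G$. Duality permutes the terms on the left and preserves $m(\psi,\cdot)$. So modulo $2$ only the self-dual $\phi$ count.

We claim that a self-dual $\phi$ with $m(\psi,\phi)\ne0$ is a parameter of $G$. It has the same cuspidal support as $\phi_\psi$, hence the same determinant. Consider a self-dual irreducible summand of $\phi$, with Weil part $\rho$ and $SU(2)$-part of dimension $c$. Then $\psi$ has a summand with Weil part $\rho$, whose other two factors have dimensions $a$ and $b$ with $c\equiv a+b-1$. The two summands have the same type, which is that of $\hat G$ by good parity. The other summands of $\phi$ come in dual pairs. This proves the claim.

Thus (6.4) and (6.5) give, for parameters of $G$,
$$\sum_{\phi_E=\phi'}n(\psi,\phi)\equiv n(\psi_E,\phi').$$
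By (2.1) and Theorem B (a), it follows that
$$t_\psi(\Pi)\equiv\sum_{\phi'\simeq\phi'^\sigma}n(\psi_E,\phi')\,[\Lambda_{\phi'}:\Pi].$$
Since $\Pi$ and $\psi_E$ are $\sigma$-stable, the omitted parameters $\phi'$ contribute in congruent pairs. So $t_\psi(\Pi)$ is congruent to the coefficient of $\Pi$ in $\Theta_{\psi_E}$, which is $\pm1$. ∎

### 6.8. Good parity, odd degree (Theorem C)

Let $\psi$ have good parity and let $l$ be odd. Apply Lemma 6.3 to the decomposition of $\psi$ into irreducible summands, and take $W=\{v\}$ in (6.1).

Fix a $\sigma$-stable $\Pi_v\in\mathcal P(\psi_E)$. Condition (4.1) for $\Pi$ reads
$$\langle\cdot,\Pi_v\rangle\,\langle\cdot,\pi\rangle^l=\alpha,$$
where $\alpha$ is a character of $\mathcal S$ independent of $\Pi_v$ and $\pi$.

As $l$ is odd, Lemma 6.2 (b) shows that exactly one $\pi$ satisfies this. For that $\pi$ we have $\langle s_\Psi,\pi\rangle=\alpha(s_\Psi)\langle s_{\psi_E},\Pi_v\rangle$. Therefore
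$$\Theta_\psi\circ\mathcal N=c\sum_{\Pi_v}\langle s_{\psi_E},\Pi_v\rangle\,z(\Pi)\,\chi_{\Pi_v,\sigma},$$
with $z(\Pi)^l=1$ and with a sign $c$ independent of $\Pi_v$. By (6.3), $c$ is an $l$-th root of unity, so $c=1$. ∎

### 6.9. Good parity, degree two (Theorem C)

Let $\psi$ have good parity and let $l=2$. Globalize $\psi$ as in Section 6.8, and choose $S$ as in Section 6.5.

Let $\mathbf F'/\mathbf F$ be a quadratic extension in which every place of $S$ splits, and put $\mathbf E'=\mathbf E\mathbf F'$. The components at $u$ show that $\Psi_{\mathbf F'}$ is persistent for $\mathbf E'/\mathbf F'$. Base change identifies its set $\mathcal A$ with that of $\Psi$.

For each $\Psi'\in\mathcal A$, the character $\varepsilon$ over $\mathbf F'$ is trivial. Indeed, the root numbers which define it are products of local root numbers of symplectic representations. These local signs do not depend on the additive character, and they equal $1$ at unramified places. The places above $S$ come in isomorphic pairs.

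Apply (6.1) over $\mathbf F'$, with $W$ the set of the two places above $v$. Let $\Pi_1$ be any $\sigma$-stable irreducible representation of $G(E)$. At both places take the same function, with twisted trace $1$ on $\Pi_1$. We require twisted trace $0$ on all the other representations occurring in $\mathcal P(\psi_E)$ or in the expansions (6.2) of the $\Psi'_v$. The left side of (6.1) becomes
$$\sum_{\Psi'\in\mathcal A}t_{\Psi'_v}(\Pi_1)^2,$$
a sum of squares of integers.

If $\Pi_1\notin\mathcal P(\psi_E)$, the right side is zero. Hence $t_\psi(\Pi_1)=0$.

If $\Pi_1\in\mathcal P(\psi_E)$, the right side has $|\mathcal P(\Psi_u)|=|\mathcal S|$ terms, each of absolute value at most $1$. The left side has $|\mathcal A|=|\mathcal S|$ terms. Each $\Psi'_v$ has good parity and restricts to $\psi_E$, so by Lemma 6.4 every term on the left is an odd square. All of them must therefore equal $1$. In particular $t_\psi(\Pi_1)=\pm1$, which is Theorem C (a) for $l=2$. ∎

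### 6.10. Arbitrary parameters (Theorem C)

Write $\psi=\psi_1\oplus\psi_0\oplus\psi_1^\vee$ with $\psi_0$ of good parity. Apply Theorem A to $\pi_{\psi_1}$ and Theorem C to $\psi_0$, and induce. We obtain
$$\Theta_\psi\circ\mathcal N=\sum_{\Pi_0}\langle s_{\psi_{0,E}},\Pi_0\rangle\ \chi_{\pi_{\psi_{1,E}}\rtimes\Pi_0^{\psi_0},\,\sigma},$$
where $\Pi_0$ runs over the $\sigma$-stable members of $\mathcal P(\psi_{0,E})$.

By (P2), each $\sigma$-stable $\Pi\in\mathcal P(\psi_E)$ occurs in $\pi_{\psi_{1,E}}\rtimes\Pi_0$ for exactly one $\Pi_0$, and it occurs there once. By uniqueness, this $\Pi_0$ is $\sigma$-stable. By (2.1), the coefficient of $\chi_{\Pi,\sigma}$ is $\langle s_{\psi_E},\Pi\rangle$ times an $l$-th root of unity. No other representation occurs.

The roots of unity are unique by linear independence of twisted characters. This proves (a), and (b) follows from (6.3). ∎

## 7. Appendix: involutions and triangular matrices

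The following is a familiar property of the Brauer homomorphism.

**Proposition 7.1.** *Let $\tau$ be an involution of a finite partially ordered set $J$, and $M$ a $\tau$-invariant unitriangular integer matrix indexed by $J$. Let $M^\tau$ be a unitriangular integer matrix, indexed by the fixed points of $\tau$, which is congruent modulo $2$ to the restriction of $M$. Then $(M^\tau)^{-1}$ is congruent modulo $2$ to the restriction of $M^{-1}$.*

**Proof.** Let $i$ and $k$ be fixed by $\tau$. In the identity $\sum_jM_{ij}(M^{-1})_{jk}=\delta_{ik}$, the terms with $j\ne\tau(j)$ occur in equal pairs. So the two restrictions are inverse to each other modulo $2$. ∎

We apply this to $GL_N$, with $\tau=\theta$, or with $\tau=\sigma$ when $l=2$. Let $J$ be the set of irreducible representations with a given $\tau$-stable cuspidal support. Let $M$ record their multiplicities in the standard modules, and let $M^\tau$ record the corresponding coefficients of twisted characters.

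The hypothesis holds by the argument which gives (2.1). Thus, when a $\tau$-stable irreducible representation is expanded in standard modules, the twisted and ordinary coefficients of each $\tau$-stable standard module have the same parity.
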